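\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathcal W}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\dd}{\mathrm d}
\numberwithin{equation}{section}
\title{Ergodicity and cutoff for non-reversible Ising dynamics under a spectral condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the Glauber dynamics of $N$ Ising spins whose interaction matrix $J$ need not be symmetric, so that detailed balance fails and the invariant distribution has no explicit form. If the operator norm of $J$ is at most $1/3$, we prove for every external field that the mixing time is $O(\log N)$, that the mixing window is $O(1)$, and that the invariant distribution satisfies approximate tensorization of variance. If the norm is below a universal constant, the dynamics has cutoff. For the Sherrington--Kirkpatrick model with any degree of asymmetry, the first three conclusions hold for inverse temperatures $\beta\le0.43$. In the same range, the ergodicity and a finite-time error estimate show that the non-equilibrium steady state has a deterministic and universal thermodynamic limit.
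\end{abstract}

\section{Introduction}

Many large systems in neuroscience and statistical physics have non-reciprocal interactions: the effect of one unit on another differs from the reverse effect. Such a system has no energy function. Its steady state is defined only through the dynamics, so the speed of convergence to that state is the first thing one needs to know about it.

The basic example is the kinetic Ising model. Let $J$ be a real $N\times N$ matrix with zero diagonal, and let $h\in\mathbb R^N$. For $x\in\{-1,1\}^N$ put
\begin{equation}\label{ising}
H_j(x)=h_j+\sum_kJ_{jk}x_k,\qquad m_j(x)=\tanh H_j(x).
\end{equation}
Each site carries an independent Poisson clock of rate one. When the clock at $j$ rings, the spin $x_j$ is replaced by a random sign of mean $m_j(x)$. We write $X_t$ for this process, $P_t$ for its semigroup and $\pi$ for its invariant distribution. If $J$ is symmetric, $\pi$ is the Ising Gibbs measure. In general no formula for $\pi$ is available.

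The main disordered example is the Sherrington--Kirkpatrick (SK) model with asymmetric bonds, studied by Crisanti and Sompolinsky \cite{CS} and by Eissfeller and Opper \cite{EO}:
\begin{equation}\label{SK}
J_{ij}=\frac{\beta}{\sqrt N}\big(G_{ij}\cos\varphi+G_{ji}\sin\varphi\big)\quad(i\ne j),\qquad h_i=h_0.
\end{equation}
Here the $G_{ij}$ are independent copies of a sub-Gaussian variable with mean zero and variance one. The correlation of $J_{ij}$ and $J_{ji}$ is $\eta=\sin2\varphi$. The usual, reversible SK model is the case $\eta=1$.

For $\varepsilon\in(0,1)$ let
\[
t_x(\varepsilon)=\inf\{t\ge0:\|\delta_xP_t-\pi\|_{\TV}\le\varepsilon\},\qquad \tmix(\varepsilon)=\max_xt_x(\varepsilon).
\]
A sequence of models has \emph{cutoff} if $\tmix(\varepsilon)/\tmix(1-\varepsilon)\to1$ for every $\varepsilon$. We address two questions.
\begin{enumerate}
\item Does a small operator norm $\|J\|$ imply rapid mixing and cutoff when there is no detailed balance?
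\item Does the steady state of \eqref{SK} have a limit as $N\to\infty$ for partially symmetric couplings, where there is no Gibbs measure and the rows of $J$ are dependent?
\end{enumerate}

The classical criteria that do not need reversibility are of Dobrushin type \cite{Liggett,Hayes}. They require the matrix of \emph{absolute} influences to be small. For \eqref{SK} that matrix has norm of order $\beta\sqrt N$, so these criteria cover no fixed $\beta>0$.

For symmetric $J$, Bauerschmidt and Bodineau \cite{BB} found that a condition on the spectrum of $J$ itself gives a logarithmic Sobolev inequality. Eldan, Koehler and Zeitouni \cite{EKZ} obtained the spectral gap of Glauber dynamics when $\lambda_{\max}(J)-\lambda_{\min}(J)<1$, and optimal mixing was proved in \cite{AJKPV}. For the symmetric SK model this means $\beta<1/4$, a range extended to about $0.295$ in \cite{AKV} and to $1/2$ by Wang \cite{Wang}. All of these results concern an explicit Gibbs measure. Rigorous work on asymmetric spin glass dynamics includes \cite{Grunwald} and, for soft spins, \cite{BG,DLZ,AH}. It treats the mean-field limit of trajectories rather than the mixing time.

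Cutoff at high temperature is known for the Curie--Weiss model \cite{LLP}. Lubetzky and Sly \cite{LS} proved it for the Ising model on every graph of maximal degree $d$ when $\beta d$ is below a universal constant, which is again a Dobrushin-type condition. Salez \cite{Salez}, and Pedrotti and Salez \cite{PS}, derive cutoff from variance bounds for the law at time $t$ under curvature assumptions. To our knowledge, neither rapid mixing for non-symmetric $J$ nor cutoff for general $J$ has been proved from a bound on $\|J\|$ alone.

We follow the strategy that Jin, Li, Ye and Zhou \cite{JLYZ} used for the Random Batch Method, another dynamics with an unknown invariant distribution. It has two ingredients.
\begin{enumerate}
\item \textbf{Ergodicity uniform in $N$.} One attaches a contracting quantity to each component, sums over the components, and absorbs the interaction as a perturbation. In \cite{JLYZ}, following Eberle \cite{Eberle}, the quantity is a coupling distance, which loses the signs of the interaction. We use instead the variance that remains at site $i$ when the \emph{whole past of all other spins} is known. The interaction then enters through a bilinear form, and is controlled by an operator norm.
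\item \textbf{Finite-time error.} Two dynamics are compared over a short time, and the ergodicity carries the comparison over to all times. We compare first two neighbouring initial states, and then the exact dynamics with one that updates random batches of spins in parallel.
\end{enumerate}

The results are as follows. If $\|J\|\le1/3$, then for every $h$, every initial state $x$ and every $\varepsilon\in(0,1/2)$,
\begin{equation}\label{main}
\tmix(\varepsilon)\le10\log\frac{5N}{\varepsilon},\qquad t_x(\varepsilon)-t_x(1-\varepsilon)\le15\log\frac1\varepsilon.
\end{equation}
There is also a universal $r_0>0$ such that every sequence of models with $\|J\|\le r_0$ and $N\to\infty$ has cutoff. For \eqref{SK}, bounds of the form \eqref{main} hold for all $\eta\in[-1,1]$ and $\beta\le0.43$, and in this range the second question has a positive answer.

Section \ref{sec:erg} proves the ergodicity and the cutoff. Section \ref{sec:err} estimates the error of random batch updates and deduces the thermodynamic limit. The proofs of four lemmas are in the Appendix.

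\section{Geometric Ergodicity and Cutoff}\label{sec:erg}

We first treat a general update rule, and then specialize to \eqref{ising} and \eqref{SK}. Throughout, $|\cdot|$ is the Euclidean norm and $\|\cdot\|$ is the corresponding operator norm.

\subsection{General model}

Let $m_j:\{-1,1\}^N\to(-1,1)$ be arbitrary functions such that $m_j$ does not depend on $x_j$. Write $x^{(i)}$ for $x$ with spin $i$ flipped, and $x^{-i}$ for $x$ with spin $i$ removed. Set
\[
\partial_if(x)=\tfrac12x_i\big(f(x)-f(x^{(i)})\big),\qquad\nabla f=(\partial_if)_{i=1}^N.
\]
The function $\partial_if$ depends only on $x^{-i}$. Spin $j$ flips at rate $c_j=(1-x_jm_j)/2>0$, so the chain is irreducible. Its generator and carr\'e du champ are
\[
Lf=\sum_j(m_j-x_j)\partial_jf,\qquad \Gamma(f)=L(f^2)-2fLf=4\sum_jc_j(\partial_jf)^2.
\]
Let $s_j=1-m_j^2$, and let $A_{ij}=\partial_im_j$ be the signed influence of $i$ on $j$. Define
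\begin{equation}\label{thetachi}
\theta=\max_x\bigg\|\Big(\frac{A_{ij}(x)}{\sqrt{s_j(x)}}\Big)_{i,j}\bigg\|,\qquad
\chi=\max_{x,i}\sum_j\frac{A_{ij}(x)^2}{4c_j(x)},\qquad
\rho=1-\frac\chi2-\sqrt{\theta^2+\frac{\chi^2}4}.
\end{equation}

\begin{assumption}[influence]\label{ass}
We have $\theta^2+\chi<1$ and $\chi\le1/3$.
\end{assumption}

The first condition is equivalent to $\rho>0$. The second is needed only for Lemma \ref{lem:grad} and its consequences.

Fix an initial state $X_0=x$, a time $T$ and a function $f$. For $0\le t\le T$ let $u_t=P_{T-t}f$, and put
\[
v_i=\partial_iu_t(X_t),\qquad w_i=\Var\big(X_t^i\,\big|\,X^{-i}_r,\ 0\le r\le t\big)\in[0,1].
\]
We follow three quantities:
\begin{equation}\label{VPhi}
V(t)=\Var u_t(X_t),\qquad\Phi(t)=\E\sum_iw_iv_i^2,\qquad\Psi(t)=\E\sum_is_i(X_t)v_i^2.
\end{equation}
Since $u_t(X_t)$ is a martingale, $V'(t)=\E\,\Gamma(u_t)(X_t)$. The next lemma is the central estimate.

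\begin{lemma}[$\Phi$-inequality]\label{lem:phi}
The function $\Phi$ is absolutely continuous, and for almost every $t$,
\begin{equation}\label{phiineq}
V'\ge\Phi+\Psi,\qquad\Phi'\ge V'-2\theta\sqrt{\Phi\Psi}-\chi\Phi.
\end{equation}
\end{lemma}

The proof is in the Appendix. The term with $\theta$ is the transfer of sensitivity between sites. The term with $\chi$ accounts for the information about spin $i$ that is revealed by the flips of the other spins.

\begin{theorem}[contractivity]\label{thm:contr}
Under Assumption \ref{ass}, let $\nu$ be either $\pi$ or one of the laws $\delta_xP_t$. Then for all $f$ and all $s\ge0$,
\begin{align}
\Var_\nu(f)&\le\frac1\rho\sum_i\E_\nu\Var_\nu(f\,|\,x^{-i})\le\frac1\rho\,\E_\nu|\nabla f|^2,\label{AT}\\
\Var_\nu(P_sf)&\le e^{-\rho s}\Var_{\nu P_s}(f).\label{decay}
\end{align}
\end{theorem}

\begin{proof}
The largest eigenvalue of $\left(\begin{smallmatrix}\chi&\theta\\\theta&0\end{smallmatrix}\right)$ is $1-\rho$. Hence
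\[
2\theta\sqrt{\Phi\Psi}+\chi\Phi\le(1-\rho)(\Phi+\Psi)\le(1-\rho)V',
\]
and \eqref{phiineq} gives $\Phi'\ge\rho V'$. As $\Phi(0)=V(0)=0$, we obtain
\begin{equation}\label{chain}
V'\ge\Phi\ge\rho V.
\end{equation}
Therefore $V(t)\le e^{-\rho(T-t)}V(T)$, which is \eqref{decay} for $\nu=\delta_xP_t$ and $T=t+s$.

Conditioning on less increases the expected conditional variance, so
\[
\rho\Var f(X_T)\le\Phi(T)=\sum_i\E\Var\big(f(X_T)\,\big|\,X^{-i}_r,\ r\le T\big)\le\sum_i\E\Var\big(f(X_T)\,\big|\,X_T^{-i}\big).
\]
The last conditional variance is at most $(\partial_if)^2$. This proves \eqref{AT} for $\nu=\delta_xP_T$. Since $\delta_xP_t\to\pi$ and $\pi$ has full support, both inequalities pass to $\pi$.
\end{proof}

To turn variance bounds into total variation bounds, we use an elementary inequality. It plays the role of the transport inequality of \cite{PS}. For any probability measures $\mu,\nu$ on the cube and any function $g$,
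\begin{equation}\label{overlap}
|\mu(g)-\nu(g)|\sqrt{1-\|\mu-\nu\|_{\TV}}\le\sqrt{\Var_\mu(g)}+\sqrt{\Var_\nu(g)}.
\end{equation}
Indeed, suppose $\omega=1-\|\mu-\nu\|_{\TV}>0$ and let $\kappa=(\mu\wedge\nu)/\omega$. By Jensen's inequality, $|\kappa(g)-\mu(g)|^2\le\Var_\mu(g)/\omega$, and the same holds for $\nu$.

\begin{theorem}[mixing]\label{thm:mix}
Under Assumption \ref{ass}, for every $x$ and every $\varepsilon\in(0,1/2)$,
\begin{equation}\label{mix}
t_x(\varepsilon)-t_x(1-\varepsilon)\le\frac3\rho\log\frac1\varepsilon,\qquad\tmix(\varepsilon)\le\frac2\rho\log\frac{5N}\varepsilon.
\end{equation}
\end{theorem}

\begin{proof}
Let each of $\mu,\nu$ be a point mass or $\pi$, and put $d(t)=\|\mu P_t-\nu P_t\|_{\TV}$. Apply \eqref{overlap} to $\mu P_t$, $\nu P_t$ and $g=P_sf$, where $f$ is an indicator function. By \eqref{decay} both variances are at most $e^{-\rho s}/4$. Maximizing over $f$ gives
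\begin{equation}\label{cutineq}
d(t+s)^2\big(1-d(t)\big)\le e^{-\rho s}.
\end{equation}
The choice $\mu=\delta_x$, $\nu=\pi$, $t=t_x(1-\varepsilon)$ gives the first bound in \eqref{mix}.

For the second bound take $\mu=\delta_x$ and $\nu=\delta_{x^{(i)}}$. Condition both processes on the clock at $i$ ringing first at time $r\le1/2$. Until then, the other spins form Markov chains whose rates $c_j^+$ and $c_j^-$ are obtained by freezing spin $i$ at $+1$ and at $-1$. The relative entropy of their path laws on $[0,r]$ is at most
\[
r\max\sum_{j\ne i}\Big(c_j^+\log\frac{c_j^+}{c_j^-}-c_j^++c_j^-\Big)\le r\max\sum_{j\ne i}\frac{(c_j^+-c_j^-)^2}{c_j^-}\le4\chi r\le4r,
\]
where the maxima are over $x^{-i}$, and we used $|c_j^+-c_j^-|=|A_{ij}|$. By Pinsker's inequality the two path laws are within $\sqrt{2r}$ in total variation. From time $r$ on, the evolution is determined in law by $X_r^{-i}$, in the same way for both processes. Thus
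\[
1-d(\tfrac12)\ge\int_0^{1/2}e^{-r}\big(1-\sqrt{2r}\big)\dd r\ge\frac{e^{-1/2}}6>\frac1{10}.
\]
Now \eqref{cutineq} gives $d(t)\le5e^{-\rho t/2}$ for $t\ge1/2$, and this bound is trivial for $t<1/2$. Any two states are joined by at most $N$ flips. The triangle inequality and convexity give $\|\delta_xP_t-\pi\|_{\TV}\le5Ne^{-\rho t/2}$.
\end{proof}

Section \ref{sec:err} also needs a gradient estimate of Bakry--\'Emery type \cite{BE}. It is deduced from \eqref{chain} in the Appendix.

\begin{lemma}[gradient]\label{lem:grad}
Under Assumption \ref{ass}, for all $f$ and $T\ge0$,
\[
|\nabla P_Tf|^2\le\frac6\rho\,e^{-\rho T/3}P_T|\nabla f|^2.
\]
\end{lemma}

\subsection{Kinetic Ising model}

We return to \eqref{ising}. Define the matrices
\[
K_{ij}=\tanh(2J_{ij}),\qquad S_{ij}=\frac{K_{ij}^2}{1-|K_{ij}|}.
\]

\begin{lemma}[spectral condition]\label{lem:spec}
For every external field $h$,
\begin{equation}\label{spec}
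\theta^2\le\frac{\|K\|^2+\|S\|^2}4,\qquad\chi\le\frac4{27}\max_i\sum_j\frac{K_{ji}^2}{(1-|K_{ji}|)^2}.
\end{equation}
If $\|J\|\le1/3$, then Assumption \ref{ass} holds and $\rho\ge1/5$.
\end{lemma}

\begin{proof}
Flipping spin $i$ changes $H_j$ by $-2J_{ji}x_i$. The addition formula for $\tanh$ gives
\begin{equation}\label{A}
A_{ij}=\frac{s_jK_{ji}}{2(1-x_im_jK_{ji})},\qquad\Big|A_{ij}-\frac12s_jK_{ji}\Big|\le\frac12s_j|m_j|S_{ji}.
\end{equation}
So the matrix in the definition of $\theta$ maps $z\in\mathbb R^N$ to a vector of norm at most
\[
\frac{\|K\|}2\Big(\sum_js_jz_j^2\Big)^{1/2}+\frac{\|S\|}2\Big(\sum_js_jm_j^2z_j^2\Big)^{1/2}.
\]
The Cauchy--Schwarz inequality and $s_j(1+m_j^2)\le1$ give the bound on $\theta$. With $y=x_jm_j$ we have $s_j^2/(4c_j)=(1-y)(1+y)^2/2\le16/27$, which gives the bound on $\chi$.

Now let $r=\|J\|\le1/3$. Every row and column of $J$ has Euclidean norm at most $r$. Moreover
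\[
|K_{ij}-2J_{ij}|\le\tfrac83|J_{ij}|^3,\qquad\frac{|K_{ij}|}{1-|K_{ij}|}=\frac{e^{4|J_{ij}|}-1}2\le4.2\,|J_{ij}|.
\]
The norm of a matrix is at most the largest of its absolute row and column sums. Hence
\begin{equation}\label{small}
\|K\|\le2r+\tfrac83r^3,\qquad\|S\|\le8.4\,r^2,\qquad\chi\le\tfrac4{27}(4.2\,r)^2.
\end{equation}
This gives $\theta^2\le0.365$, $\chi\le0.291$ and $\rho>0.23$.
\end{proof}

A bounded window implies cutoff once the mixing time diverges. The next lemma, proved in the Appendix, shows that the initial state is remembered for a time of order $\log N$. Let $M_T(x)=\E_xX_T\in\mathbb R^N$, and let $M$ be the mean of $\pi$.

\begin{lemma}[memory]\label{lem:mem}
There is a universal $r_0\in(0,1/8]$ with the following property. If $\|J\|\le r_0$, then for all $h$ and $T\ge0$,
\[
\max_x|M_T(x)-M|^2\ge\tfrac12Ne^{-3T}.
\]
If instead $J$ is symmetric and $\|J\|\le1$, then the left side is at least $cNe^{-2T}$, where $c>0$ depends only on $\max_i|h_i|$.
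\end{lemma}

\begin{theorem}[rapid mixing and cutoff]\label{thm:cut}
Let $J$ be any real matrix with zero diagonal, and let $h\in\mathbb R^N$.
\begin{enumerate}
\item[(i)] If $\|J\|\le1/3$, then \eqref{main} holds, and \eqref{AT} and \eqref{decay} hold with $\rho=1/5$.
\item[(ii)] If $\|J\|\le r_0$, then also $\tmix(1-\varepsilon)\ge\frac13\log(\varepsilon N/40)$. Every sequence of such models with $N\to\infty$ therefore has cutoff, with a window of order one.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) follows from Lemma \ref{lem:spec} and Theorems \ref{thm:contr} and \ref{thm:mix}.

For (ii), take $g(y)=e\cdot y$ with $|e|=1$. By \eqref{AT}, the variance of $g$ is at most $1/\rho$ under $\delta_xP_T$ and under $\pi$. Optimizing \eqref{overlap} over $e$ gives
\begin{equation}\label{lower}
|M_T(x)-M|^2\big(1-\|\delta_xP_T-\pi\|_{\TV}\big)\le\frac4\rho.
\end{equation}
At $T=\tmix(1-\varepsilon)$, Lemma \ref{lem:mem} yields $\frac12\varepsilon Ne^{-3T}\le20$. Finally, maximizing over $x$ in \eqref{main} gives $\tmix(\varepsilon)-\tmix(1-\varepsilon)\le15\log(1/\varepsilon)$.
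\end{proof}

\begin{remark}
Suppose the Euclidean norms of the rows and columns of $J$ tend to zero uniformly. Then \eqref{spec} gives $\rho\ge1-\|J\|-o(1)$. The resulting threshold $\|J\|<1$ is sharp, as the Curie--Weiss model shows \cite{LLP}.
\end{remark}

\begin{remark}
We have not computed $r_0$ or located the cutoff time. For general $J$ with $r_0<\|J\|\le1/3$, we prove the bounded window but not the divergence of the mixing time.
\end{remark}

\subsection{Asymmetric SK model}

Let $\beta_*=0.432\ldots$ be the positive root of $4\beta^4+\frac{124}{27}\beta^2=1$.

\begin{corollary}[SK model]\label{cor:SK}
Consider \eqref{SK} with $\beta<\beta_*$ and any $\varphi,h_0$. There is $\rho_0=\rho_0(\beta)>0$ such that, with probability tending to one, $\|J\|\le1$ and Assumption \ref{ass} holds with $\rho\ge\rho_0$. In particular \eqref{AT}, \eqref{decay} and \eqref{mix} hold with $\rho_0$ in place of $\rho$. If also $\beta<r_0/2$ or $\eta=1$, then cutoff holds in probability.
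\end{corollary}

\begin{proof}
We use the following consequence of the norm bounds of Brailovskaya and van Handel \cite[Section 2]{BvH}. Let $Y$ be a sum of independent centred $N\times N$ matrices, each of norm at most $R$. Suppose that $\|\E YY^{\mathsf T}\|$ and $\|\E Y^{\mathsf T}Y\|$ are at most $\sigma^2$, and that the covariance matrix of the entries of $Y$ has norm at most $b^2$. Then, with probability $1-O(1/N)$,
\[
\|Y\|\le2\sigma+C\big(\sqrt{b\sigma}+b+R^{1/3}\sigma^{2/3}+R\big)\log N.
\]
Truncate the $G_{ij}$ at level $\log N$ and recentre them. With probability tending to one, this changes $J$ by $o(1)$ in norm. Take one summand for each pair $\{i,j\}$. We may use $\sigma=\beta$, $b=O(N^{-1/2})$ and $R=O(N^{-1/2}\log N)$. Hence $\|J\|\le2\beta+o(1)$.

Sub-Gaussian tails, Bernstein's inequality and a union bound show that $\max|J_{ij}|=o(1)$, and that all rows and columns have squared norm $\beta^2+o(1)$. Arguing as for \eqref{small}, we get $\|K\|\le4\beta+o(1)$ and $\|S\|\le4\beta^2+o(1)$. So
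\[
\theta^2\le4\beta^2+4\beta^4+o(1),\qquad\chi\le\tfrac{16}{27}\beta^2+o(1),
\]
which proves the first claim. Cutoff follows from \eqref{mix}, \eqref{lower} and Lemma \ref{lem:mem}.
\end{proof}

For $\eta=1$, rapid mixing is known in a larger range of $\beta$ \cite{Wang}. The point of Corollary \ref{cor:SK} is that it holds for every $\eta$.

\section{Error Estimation of Invariant Distributions}\label{sec:err}

We now use the ergodicity to study $\pi$ itself, in three steps.
\begin{enumerate}
\item \textbf{Random batch updates.} A number of parallel update rounds that does not depend on $N$ approximates $\pi$ to any given accuracy in normalized Wasserstein distance.
\item \textbf{Limit in finite time.} For the SK model, a fixed number of rounds has a deterministic limit as $N\to\infty$.
\item \textbf{Limit of the steady state.} The triangle inequality transfers this limit to $\pi$.
\end{enumerate}

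\subsection{Random batch updates}

Let $\W_1$ be the Wasserstein distance for the cost $\frac1N\sum_i|x_i-y_i|$. Fix $\tau>0$. In each round, put every site in the batch independently with probability $p=1-e^{-\tau}$. Then resample all spins of the batch independently and simultaneously, with means $m_j$ evaluated at the current state. Denote the state after $n$ rounds by $\tilde X_{n\tau}$. All transition probabilities are positive, so this chain has a unique invariant distribution $\tilde\pi$.

\begin{theorem}[error]\label{thm:err}
Suppose the model \eqref{ising} satisfies Assumption \ref{ass}. For every initial state and every $n\ge0$,
\begin{equation}\label{err}
\W_1\big(\mathrm{Law}(\tilde X_{n\tau}),\pi\big)\le\frac{10}{\sqrt\rho}\,e^{-\rho n\tau/6}+\frac{30\|J\|}{\rho^{3/2}}\sqrt\tau.
\end{equation}
In particular, $\W_1(\tilde\pi,\pi)\le30\|J\|\rho^{-3/2}\sqrt\tau$.
\end{theorem}

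\begin{proof}
Let $f$ be $1$-Lipschitz for the cost, so that $|\nabla f|\le N^{-1/2}$. Put $T=n\tau$ and $u_t=P_{T-t}f$. By Lemma \ref{lem:grad},
\[
|\nabla u_t|\le\ell(t):=\sqrt{\frac6{\rho N}}\;e^{-\rho(T-t)/6}.
\]
Join two states by flipping the spins at which they differ, in uniformly random order. When $k$ spins remain, the next flip changes $u_0$ by at most $2\ell(0)/\sqrt k$ on average. Summing over $k$ bounds the oscillation of $u_0$ by $4\sqrt N\ell(0)$. Hence
\begin{equation}\label{e1}
|P_Tf(x)-\pi(f)|\le10\rho^{-1/2}e^{-\rho T/6}.
\end{equation}

Next, extend $\tilde X$ to continuous time. On $[k\tau,(k+1)\tau)$ run the Poisson clocks, but use the frozen means $m_j(\tilde X_{k\tau})$. Write $\underline t=\tau\lfloor t/\tau\rfloor$ and $m=(m_j)_j$. Dynkin's formula gives
\[
\E_xf(\tilde X_T)-P_Tf(x)=\int_0^T\E\Big[\big(m(\tilde X_{\underline t})-m(\tilde X_t)\big)\cdot\nabla u_t(\tilde X_t)\Big]\dd t.
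\]
Within one round,
\[
\E|m(\tilde X_{\underline t})-m(\tilde X_t)|\le\|J\|\,\E|\tilde X_{\underline t}-\tilde X_t|\le2\|J\|\sqrt{N\tau}.
\]
Since $\int_0^T\ell\le6\sqrt6\,\rho^{-3/2}N^{-1/2}$, we obtain
\begin{equation}\label{e2}
|\E_xf(\tilde X_T)-P_Tf(x)|\le30\|J\|\rho^{-3/2}\sqrt\tau.
\end{equation}
Adding \eqref{e1} and \eqref{e2} and using Kantorovich duality proves \eqref{err}. The last claim follows as $n\to\infty$.
\end{proof}

\begin{remark}
Theorem \ref{thm:err} is an analogue for spin systems of the $O(\sqrt\tau)$ bound in \cite{JLYZ}. Updates based on outdated spins were analysed under Dobrushin's condition in \cite{DOR,DDJ}. The comparison of invariant distributions through Glauber generators appears in \cite{BN,RR}.
\end{remark}

\subsection{Limit in finite time}

From now on $J$ is given by \eqref{SK} with $\beta<\beta_*$. For Lipschitz functions $\psi_0,\psi_1:\mathbb R\to\mathbb R$, consider
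\[
O_N(x)=\frac1N\sum_i\big[\psi_0(H_i(x))+x_i\psi_1(H_i(x))\big].
\]
These observables determine the joint empirical law of spins and local fields. If $\|J\|\le1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{Olip}
|O_N(x)|\le C,\qquad|O_N(x)-O_N(y)|\le\frac{C|x-y|}{\sqrt N}\qquad\text{for }x,y\in[-1,1]^N,
\end{equation}
where $C$ depends only on $\psi_0,\psi_1,h_0$.

We will twice use the following approximation principle. Let $\xi_N$ be real random variables. Suppose that for every $\varepsilon>0$ there are variables $\xi_N^\varepsilon$ and a constant $\lambda_\varepsilon$ with
\begin{equation}\label{approx}
\xi_N^\varepsilon\to\lambda_\varepsilon\ \text{in probability},\qquad\limsup_{N\to\infty}\mathbb P(|\xi_N-\xi_N^\varepsilon|>\varepsilon)\le\varepsilon.
\end{equation}
Then $|\lambda_\varepsilon-\lambda_{\varepsilon'}|\le\varepsilon+\varepsilon'$ whenever $\varepsilon+\varepsilon'<1$. Consequently $\xi_N$ converges in probability to $\lim_{\varepsilon\to0}\lambda_\varepsilon$.

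\begin{lemma}[finite time]\label{lem:finite}
Fix $\tau$ and $n$, and let $\tilde X_0=(1,\dots,1)$. As $N\to\infty$, $O_N(\tilde X_{n\tau})$ converges in probability to a constant. This constant depends on the law of the disorder only through $\beta$ and $\eta$.
\end{lemma}

The proof, in the Appendix, is a reduction to a theorem of Golikov and Yang \cite{GY}.

\subsection{Limit of the steady state}

\begin{theorem}[thermodynamic limit]\label{thm:limit}
Let $\beta<\beta_*$, $\eta\in[-1,1]$ and $h_0\in\mathbb R$. There is a constant $\Lambda=\Lambda(\beta,\eta,h_0,\psi_0,\psi_1)$, independent of the law of $G_{ij}$, such that
\[
\int|O_N(x)-\Lambda|\,\pi(\dd x)\longrightarrow0\qquad\text{in probability as }N\to\infty.
\]
\end{theorem}

\begin{proof}
Given $J$, let $X$ have law $\pi$. Work on the event of Corollary \ref{cor:SK}, and fix $\delta>0$. By Theorem \ref{thm:err} we can choose first $\tau$ and then $n$, independently of $N$, so that the left side of \eqref{err} is at most $\delta$.

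Couple $X$ and $\tilde X_{n\tau}$ optimally. On the cube, $|x-y|^2=2\sum_i|x_i-y_i|$, so \eqref{Olip} gives
\[
\E\big[\,|O_N(X)-O_N(\tilde X_{n\tau})|\ \big|\ J\big]\le C\sqrt{2\delta}.
\]
As $\delta$ is arbitrary, Markov's inequality and Lemma \ref{lem:finite} verify \eqref{approx} for $\xi_N=O_N(X)$. Thus $O_N(X)$ converges in probability to a constant with the stated dependence. The uniform bound in \eqref{Olip} completes the proof.
\end{proof}

\begin{remark}
The theorem covers the magnetization. It also covers the entropy production rate per spin,
\[
\frac1N\sum_i\E_\pi\Big[c_i(x)\log\frac{c_i(x)}{c_i(x^{(i)})}\Big]=\frac1N\sum_i\E_\pi\big[H_i(\tanh H_i-x_i)\big].
\]
Our argument gives no rate of convergence in $N$.
\end{remark}

\appendix
\section{Proofs of the lemmas}

\begin{proof}[Proof of Lemma \ref{lem:phi}]
Fix $i$, and write $v=v_i$ and $w=w_i$. Let $q_\pm$ be the conditional probability of $X_t^i=\pm1$ given the path of $X^{-i}$ up to time $t$. Then $w=4q_+q_-$. For a function $g$ on the cube, let $g^\pm$ be its values at $X_t^{-i}$ with spin $i$ set to $\pm1$, and let $\bar g=q_+g^++q_-g^-$. For $j\ne i$ also put
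\[
\hat c_j=q_-c_j^++q_+c_j^-=c_j^++c_j^--\bar c_j,\qquad\delta_j=\frac{c_j^+-c_j^-}2=-\frac{X_t^jA_{ij}}2.
\]

\emph{Evolution of $w$.} The weights $q_\pm$ form the filter of a two-state chain observed through point processes; see \cite{Bremaud}. We recall its derivation. By Bayes' formula, the unnormalized weights follow the forward equation of spin $i$, are damped at rate $\sum_{j\ne i}c_j^\pm$, and are multiplied by $c_j^\pm$ when spin $j$ flips. After normalization, between flips of $X^{-i}$,
\[
q_\pm'=\frac{1\pm m_i}2-q_\pm-q_\pm\sum_{j\ne i}(c_j^\pm-\bar c_j),
\]
and therefore
\begin{equation}\label{w}
w'=4\bar c_i-2w-w\sum_{j\ne i}(\hat c_j-\bar c_j).
\end{equation}
In the filtration of $X^{-i}$, spin $j$ flips with intensity $\bar c_j$. At such a flip $q_\pm$ becomes $q_\pm c_j^\pm/\bar c_j$, so $w$ becomes $wc_j^+c_j^-/\bar c_j^{\,2}$.

\emph{Evolution of $v$.} Let $e_j(x)=u_t(x^{(j)})-u_t(x)=-2x_j\partial_ju_t(x)$. Let $v^{(j)}$ be the value of $v$ after a flip of spin $j$. Then
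\[
e_j^+=\bar e_j+2q_-(v^{(j)}-v),\qquad e_j^-=\bar e_j-2q_+(v^{(j)}-v).
\]
We have $\partial_tu_t=-Lu_t$ and $Lu_t=(m_i-x_i)\partial_iu_t+\sum_{j\ne i}c_je_j$. Applying $\partial_i$ gives, between flips of $X^{-i}$,
\begin{equation}\label{v}
v'=v-\sum_{j\ne i}\frac{c_j^+e_j^+-c_j^-e_j^-}2=v-\sum_{j\ne i}\big[\delta_j\bar e_j+\hat c_j(v^{(j)}-v)\big].
\end{equation}

\emph{Evolution of $wv^2$.} All coefficients are bounded for fixed $N$, so Dynkin's formula applies. By \eqref{w}, \eqref{v} and the jump rule, the drift of $wv^2$ is
\begin{equation}\label{drift}
4\bar c_iv^2-2wv\sum_{j\ne i}\delta_j\bar e_j+w\sum_{j\ne i}\Big[\frac{c_j^+c_j^-}{\bar c_j}(v^{(j)})^2-2\hat c_jvv^{(j)}+\hat c_jv^2\Big].
\end{equation}
Direct expansion shows that $\hat c_j\bar c_j-c_j^+c_j^-=q_+q_-(c_j^+-c_j^-)^2=w\delta_j^2$. Hence the minimum of the square bracket over $v^{(j)}$ is
\[
\hat c_jv^2\Big(1-\frac{\hat c_j\bar c_j}{c_j^+c_j^-}\Big)=-wv^2\delta_j^2\Big(\frac{q_+}{c_j^+}+\frac{q_-}{c_j^-}\Big).
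\]
By the definition of $\chi$, the last term of \eqref{drift} is at least $-\chi w^2v^2\ge-\chi wv^2$.

The variables $w,v,\delta_j$ are measurable with respect to the path of $X^{-i}$. So the bars in the first two terms of \eqref{drift} can be removed under the expectation. Also $\delta_je_j(X_t)=A_{ij}v_j$ and $A_{ii}=0$. Summing over $i$ gives
\[
\Phi'\ge V'-2\,\E\sum_{i,j}w_iv_iA_{ij}v_j-\chi\Phi.
\]
Since $w_i^2\le w_i$, the definition of $\theta$ gives
\[
\Big|\sum_{i,j}w_iv_iA_{ij}v_j\Big|\le\theta\Big(\sum_iw_iv_i^2\Big)^{1/2}\Big(\sum_js_jv_j^2\Big)^{1/2}.
\]
The Cauchy--Schwarz inequality now yields the second inequality in \eqref{phiineq}.

For the first inequality, let $z=q_+-q_-$. Then
\[
4\bar c_i=2(1-zm_i)\ge(1-z^2)+(1-m_i^2)=w_i+s_i.
\]
Multiply by $v_i^2$, sum over $i$ and take expectations.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:grad}]
Write $v_i=\partial_iu_t$, $v_{ij}=\partial_i\partial_ju_t$ and so on, and let $v=\nabla u_t$. Derivatives with a repeated index vanish. The product rule
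\begin{equation}\label{prod}
\partial_i(fg)=f\partial_ig+(\partial_if)(g-2x_i\partial_ig)
\end{equation}
gives the commutation relation
\begin{equation}\label{comm}
\partial_iLu_t=Lv_i-v_i+\sum_jA_{ij}(v_j-2x_iv_{ij}).
\end{equation}
Therefore $g_1(t)=\E|v|^2(X_t)$ satisfies
\begin{equation}\label{g1}
g_1'=\E\Big[4\sum_{i,j}c_jv_{ij}^2+2|v|^2-2v\cdot Av+4\sum_{i,j}x_iv_iA_{ij}v_{ij}\Big],
\end{equation}
where all functions are evaluated at $X_t$.

We have $4c_jv_{ij}^2+4x_iv_iA_{ij}v_{ij}\ge-v_i^2A_{ij}^2/c_j$. Using $\chi\le1/3$, $\theta\le1$ and $\Psi\le V'$, we find
\[
g_1'\ge(2-4\chi)g_1-2\theta\sqrt{g_1\Psi}\ge\tfrac13g_1-3V'.
\]
Put $c=\rho/3\le1/3$. Then $g_1(0)\le e^{-cT}g_1(T)+3\int_0^Te^{-ct}V'(t)\dd t$. Integration by parts and $V(t)\le e^{-\rho(T-t)}V(T)$ give
\[
\int_0^Te^{-ct}V'(t)\dd t\le\Big(1+\frac c{\rho-c}\Big)e^{-cT}V(T)=\tfrac32e^{-cT}V(T).
\]
Finally, $V(T)\le g_1(T)/\rho$ by \eqref{AT}. Hence $g_1(0)\le(1+\frac9{2\rho})e^{-cT}g_1(T)$, which implies the claim because $\rho\le1$.
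\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mem}]
Let $r=\|J\|\le1/8$, and let $C$ denote universal constants. We keep the notation of the previous proof. The idea is that second derivatives of $P_Tf$ decay faster than first derivatives, so a linear function stays nearly linear.

\emph{Second derivatives.} For $i\ne k$ put $B_{ikj}=\partial_i\partial_km_j$. Apply $\partial_k$ to \eqref{comm}, and use \eqref{prod} and \eqref{comm} again. This gives $\partial_k\partial_iLu_t=Lv_{ik}-2v_{ik}+R_{ik}$, where $R$ is the sum of the four off-diagonal matrices
\begin{align*}
R^1_{ik}&=\sum_j(A_{kj}v_{ij}+A_{ij}v_{jk}),&R^2_{ik}&=-2\sum_jB_{ikj}(x_iv_{ij}+x_kv_{jk}),\\
R^3_{ik}&=\sum_j(4x_ix_kB_{ikj}-2x_iA_{ij}-2x_kA_{kj})v_{ijk},&R^4_{ik}&=\sum_jB_{ikj}v_j.
\end{align*}
By \eqref{spec}, \eqref{A} and \eqref{small}, we have $\|A\|\le\theta\le Cr$ and $|A_{ij}|\le Cs_j|J_{ji}|$. Moreover $|\tanh''|\le2(1-\tanh^2)$, and $1-\tanh^2$ changes by a bounded factor under bounded shifts. So $|B_{ikj}|\le Cs_j|J_{ji}J_{jk}|$. We estimate the four terms in Hilbert--Schmidt norm.
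\begin{itemize}
\item The bound on $\|A\|$ gives $\|R^1\|_{\HS}\le Cr\|\nabla^2u_t\|_{\HS}$.
\item Cauchy--Schwarz in $j$ and $\sum_{j,k}J_{ji}^2J_{jk}^2\le r^4$ give $\|R^2\|_{\HS}\le Cr^2\|\nabla^2u_t\|_{\HS}$.
\item Cauchy--Schwarz in $j$ and $s_j^2\le4c_j$ give $\|R^3\|_{\HS}^2\le Cr^2\sum_{i\ne k}\Gamma(v_{ik})$.
\item For $R^4$ the signs of $J$ matter. Taylor expansion gives
\[
B_{ikj}=\frac{x_ix_k}4\sum_{n,l\ge1}\alpha_{nl,j}(-2x_iJ_{ji})^n(-2x_kJ_{jk})^l,\qquad\alpha_{nl,j}=\frac{\tanh^{(n+l)}(H_j)}{n!\,l!}.
\]
The function $\tanh$ is bounded and holomorphic on $|\operatorname{Im}z|\le1$, so $|\alpha_{nl,j}|\le C2^{n+l}$. Let $J^{\circ n}$ be the entrywise $n$-th power of $J$. It is a submatrix of $J^{\otimes n}$, so $\|J^{\circ n}\|\le r^n$. Up to signs of rows and columns, the $(n,l)$ term of $R^4$ is the off-diagonal part of
\[
2^{n+l-2}(J^{\circ n})^{\mathsf T}\operatorname{diag}(\alpha_{nl,j}v_j)_j\,J^{\circ l}.
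\]
Hence $\|R^4\|_{\HS}\le C\sum_{n,l\ge1}(4r)^{n+l}|v|\le Cr^2|v|$.
\end{itemize}
Let $g_2(t)=\E\|\nabla^2u_t\|_{\HS}^2(X_t)$. These bounds and Young's inequality give
\[
g_2'=\E\sum_{i\ne k}\big[\Gamma(v_{ik})+4v_{ik}^2-2v_{ik}R_{ik}\big]\ge(4-Cr)g_2-Crg_1.
\]
In the other direction, \eqref{g1} gives $g_1'\le(2+Cr)g_1+5g_2$.

\emph{Linear functions.} Choose $r_0\le1/8$ so that $Cr_0\le1/11$ in the last two inequalities. For $r\le r_0$ they imply
\[
(g_2-g_1/10)'\ge3(g_2-g_1/10).
\]
Take $f(x)=x_k$. Then $g_1(T)=1$ and $g_2(T)=0$, so $g_2\le g_1/10$ on all of $[0,T]$. It follows that $g_1'\le3g_1$. Evaluating at $t=0$ shows that $u=P_Tx_k$ satisfies, at every point of the cube,
\[
|\nabla u|^2\ge e^{-3T},\qquad\|\nabla^2u\|_{\HS}^2\le\tfrac1{10}|\nabla u|^2.
\]
Let $W_n$ be the Fourier--Walsh weight of $u$ at degree $n$. Since $n-\frac12n(n-1)\le1$ for all integers $n\ge1$, under the uniform measure we have
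\[
\Var(u)=\sum_{n\ge1}W_n\ge\sum_{n\ge1}\Big(n-\frac{n(n-1)}2\Big)W_n=\E|\nabla u|^2-\tfrac12\E\|\nabla^2u\|_{\HS}^2\ge\tfrac12e^{-3T}.
\]
Summing over $k$ shows that the uniform average of $|M_T(x)-M|^2$ is at least $\frac12Ne^{-3T}$.

\emph{Symmetric case.} The chain is now reversible, and $\E_\pi[x_k\,|\,x^{-k}]=m_k$. So the Dirichlet form of $x_k$ equals $\pi(s_k)$, which is at most $\Var_\pi(x_k)$. Jensen's inequality for the spectral measure gives $\Var_\pi(P_Tx_k)\ge e^{-2T}\pi(s_k)$.

Since $|Jx|^2\le N$, at least $3N/4$ sites have $|(Jx)_k|\le2$. Hence $\sum_ks_k\ge cN$ with $c=\frac34\cosh^{-2}(2+\max_i|h_i|)$. Summing over $k$ shows that the $\pi$-average of $|M_T(x)-M|^2$ is at least $cNe^{-2T}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:finite}]
We use this case of the non-Gaussian master theorem of \cite{GY}. Let $G$ be an $N\times N$ matrix of independent copies of a variable with mean zero, variance one and all moments finite. Start from finitely many standard Gaussian vectors in $\mathbb R^N$, independent of each other and of $G$. Form a fixed finite list of further vectors, each obtained in one of two ways:
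\begin{itemize}
\item multiply an earlier vector by $G/\sqrt N$ or $G^{\mathsf T}/\sqrt N$;
\item apply coordinatewise to earlier vectors a fixed smooth function whose derivatives of all orders are polynomially bounded.
\end{itemize}
Then the average of the coordinates of each vector converges almost surely to a constant, and this constant is the same as for Gaussian $G$.

Let $U_k^i$ be uniform on $[-1,1]$ and let $Q_k^i$ be uniform on $[0,1]$, all independent. Realize them from standard Gaussian variables through the Gaussian distribution function. The batch chain can be written as
\[
\tilde X^i_{(k+1)\tau}=\begin{cases}\operatorname{sign}\big(m_i(\tilde X_{k\tau})-U_k^i\big),&Q_k^i<p,\\ \tilde X^i_{k\tau},&Q_k^i\ge p.\end{cases}
\]
Let $J'=\beta(G\cos\varphi+G^{\mathsf T}\sin\varphi)/\sqrt N$, which differs from $J$ only on the diagonal. The event $\mathcal G=\{\|J\|\le1,\ \|J'-J\|\le N^{-1/4}\}$ has probability tending to one.

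Take a smooth function $\sigma_\delta:\mathbb R\to[-1,1]$ that equals the sign function outside $[-\delta,\delta]$. Define $Z_0=(1,\dots,1)$ and
\[
Z_{k+1}^i=(1-\lambda_k^i)Z_k^i+\lambda_k^i\,\sigma_\delta\big(\tanh(h_0+(J'Z_k)_i)-U_k^i\big),\qquad\lambda_k^i=\frac{1+\sigma_\delta(p-Q_k^i)}2.
\]
The quoted theorem applies to these vectors. The functions $\psi_0,\psi_1$ are uniform limits of smooth functions with bounded derivatives, and $\|J'-J\|\to0$ in probability. Hence $O_N(Z_n)$ converges in probability to a constant that does not depend on the law of $G_{ij}$.

It remains to remove the smoothing. If $a,a'\in[-1,1]$ and $U$ is uniform on $[-1,1]$, then
\[
\mathbb P\big(\sigma_\delta(a'-U)\ne\operatorname{sign}(a-U)\big)\le\delta+\tfrac12|a-a'|.
\]
Also, $\lambda_k^i$ differs from the indicator of $\{Q_k^i<p\}$ with probability at most $2\delta$. The variables $U_k,Q_k$ are independent of $G$ and of the earlier rounds. So $D_k=N^{-1}\E[\mathbf 1_{\mathcal G}|Z_k-\tilde X_{k\tau}|^2]$ satisfies
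\[
D_0=0,\qquad D_{k+1}\le D_k+C\big(\delta+\sqrt{D_k}+N^{-1/4}\big).
\]
Since $n$ is fixed, $\limsup_ND_n\to0$ as $\delta\to0$. By \eqref{Olip} and \eqref{approx}, $O_N(\tilde X_{n\tau})$ converges in probability to the same constant as for Gaussian $G$. For Gaussian $G$, the law of $J$ depends only on $\beta$ and $\eta$.
\end{proof}

\end{document}
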